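\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Hom}{\mathrm{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Commensurated subgroups of $p$-adic lattices]{Radon--Nikodym cocycles and the Margulis--Zimmer conjecture for $p$-adic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be an absolutely almost simple, simply connected group over a number field, compact at every archimedean place. We prove the Margulis--Zimmer conjecture on commensurated subgroups for the higher rank $S$-arithmetic subgroups of $\bG$ when $\bG$ has type $A_1$, when $S$ contains a place at which $\bG$ is split of rank at least two (most quasi-split places will also do), and when $S$ is infinite. In particular, an infinite commensurated subgroup of a lattice in $\SL_n(\Q_p)$, $n\geq3$, has finite index.

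The proof attaches stable subgroups to a cocycle with values in a totally disconnected group. A commuting group forces their Radon--Nikodym cocycle to come from the boundary, and a sharp spectral estimate then shows that it vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lattice of higher rank has very few subgroups that are stable under conjugation. The model statement is Margulis' normal subgroup theorem \cite{Ma}, which Bader and Shalom \cite{BS} extended to lattices in products. Both proofs move the question to a boundary, where the presence of commuting subgroups leaves only the obvious possibilities.

In the late 1970s, Margulis and Zimmer asked what happens if normality is required only up to finite index. A subgroup $\Lambda\leq\Gamma$ is \textit{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for every $\gamma\in\Gamma$. Let $k$ be a number field, $\bG$ an absolutely almost simple, simply connected $k$-group, and $S$ a set of places containing the archimedean ones. A subgroup of $\bG(k)$ is \textit{$S$-arithmetic} if it is commensurable with $\bG(\cO_S)$. We follow the formulation of Shalom and Willis \cite{SW}.

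\begin{conjecture}[Margulis--Zimmer]\label{conj}
Let $\Gamma$ be $S$-arithmetic, with $\sum_{v\in S}\mathrm{rank}_{k_v}\bG\geq2$. Then every commensurated subgroup of $\Gamma$ is finite or $S'$-arithmetic for some $S'\subseteq S$.
\end{conjecture}

Venkataramana \cite{Ve} proved this for $\bG(\Z)$ when the $\Q$-rank is at least two. Shalom and Willis \cite{SW} treated Chevalley groups, apart from $\SL_2$ over $\Q$ and over imaginary quadratic fields. Recently Shalom, Venkataramana and Willis \cite{SVW} settled all non-uniform irreducible lattices in real semisimple groups of higher rank, together with $S$-arithmetic versions. All three papers concern isotropic groups. In another direction, Brody, Fisher, Mj and van Limbeek \cite{BFMvL} derived cases of the conjecture from the Greenberg--Shalom hypothesis on dense commensurators. That hypothesis is open, although it holds for normal subgroups of lattices \cite{FMvL}.

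We work at the opposite extreme. Call $\bG$ \textit{definite} if $\bG(k_v)$ is compact for every archimedean $v$. Then $\Gamma$ has no unipotent elements, and for finite $S$ it is a cocompact lattice in a product of $p$-adic groups. By Margulis' arithmeticity theorem, every irreducible higher rank lattice in such a product arises in this way. We know of no earlier case of Conjecture~\ref{conj} for a definite group.

Call a finite place $v$ \textit{good} if $\mathrm{rank}_{k_v}\bG\geq2$ and, over $k_v$, the group $\bG$ is either $\SL_m$ of a division algebra, or quasi-split and not of type ${}^2A_{2n}$, ${}^3D_4$ or ${}^6D_4$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\bG$ be definite. Conjecture~\ref{conj} holds in each of the following cases:
\begin{enumerate}
\item[(a)] $\bG$ has type $A_1$;
\item[(b)] $S$ contains a good place;
\item[(c)] $S$ is infinite.
\end{enumerate}
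\end{thm}

If $\bG$ is not of type $A_1$, then every place where it splits is good. If it is also not of type ${}^2A_{2n}$, ${}^3D_4$ or ${}^6D_4$, then all but finitely many places are good, so the theorem omits only finitely many sets $S$. For instance, it applies to $\mathrm{Spin}(f)(\Z[1/p])$ for every positive definite integral form $f$ in at least five variables and every $p\nmid 2\,\mathrm{disc}f$. We do not settle the remaining finite sets $S$, nor do we treat indefinite groups or function fields; see Remark~\ref{rem:left}.

\begin{cor}\label{cor:main}
Let $F$ be a finite extension of $\Q_p$. Let $\Gamma$ be a lattice in $\SL_n(F)$, $n\geq3$, or in any split, simply connected, almost simple group of rank at least two over $F$. Then every commensurated subgroup of $\Gamma$ is finite or has finite index. Consequently, every homomorphism from $\Gamma$ to a totally disconnected locally compact group has discrete or relatively compact image.
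\end{cor}

The method comes from the non-commutative intermediate factor theorem of Amrutam, Jiang and Zhou \cite{AJZ}, which builds on \cite{BS}. There, the Radon--Nikodym derivatives attached to one factor of a product are controlled by the commuting factor, and ergodicity forces them to come from the boundary. We use this idea, though not their theorem, for Haar measures on subgroups of the completion $H$ of $\Gamma$ along $\Lambda$. Let $\ell(a)$ denote the rate at which the indices $[\Lambda:\Lambda\cap\gamma\Lambda\gamma^{-1}]$ grow along a typical geodesic of direction $a$. The key ingredient is the following statement, made precise in Propositions~\ref{prop:stable} and~\ref{prop:RN}.

\begin{thm}\label{thm:key}
There is a $\Gamma$-equivariant Borel map from the flag variety $G/Q$ determined by $a$ to the closed, locally elliptic subgroups of $H$, whose Radon--Nikodym cocycle has mean $\ell(a)$ along $a$. If $a$ commutes with a subgroup that has a spectral gap, then this cocycle is cohomologous to a character of $Q$.
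\end{thm}

The first half is a multiplicative ergodic theorem for totally disconnected groups. For a single automorphism, the corresponding objects are the scale and the contraction group of Willis and Baumgartner--Willis \cite{Wi,BW}. For cocycles, horofunctions with the correct slope were found by Gou\"ezel and Karlsson \cite{GK}. What we need in addition is a canonical choice, and we obtain it by sampling the geodesic at sparse random times.

The same tool splits off any place at which $\Lambda$ is bounded, with no restriction on the type of $\bG$. This gives a case of the $p$-adic Greenberg--Shalom problem.

\begin{thm}\label{thm:spare}
Let $\bG$ be definite, $S$ finite, and $\Lambda$ an infinite commensurated subgroup of an $S$-arithmetic group. If $\Lambda$ is bounded in $\bG(k_v)$ for some $v\in S$ at which $\bG$ is isotropic, then $\Lambda$ is $S'$-arithmetic for some $S'\subset S$.
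\end{thm}

\subsection*{Organization of this paper}
Section~\ref{sec:prelim} collects the spectral estimates and proves Theorem~\ref{thm:key}. Section~\ref{sec:vanish}, the core of the paper, shows that $\ell$ vanishes. In Section~\ref{sec:compact} we deduce that $H$ is compact. Theorem~\ref{thm:spare} is proved in Section~\ref{sec:spare}, and Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
The group $\bG$ is definite. Places where $\bG$ is compact do not affect commensurability classes, and we drop them from the notation. Until Section~\ref{sec:end}, $S$ is a finite set of isotropic places of total rank at least two. We put $G_v=\bG(k_v)$ and $G=\prod_{v\in S}G_v$, and $\Gamma$ is a subgroup of finite index in $\bar\Gamma=\bG(\cO_S)$. The spaces $X=\Gamma\backslash G$ and $\bar X=\bar\Gamma\backslash G$ carry their invariant probability measures, and $|E|$ is the measure of a set $E$.

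We use the following standard facts \cite{Ma,PR}. The group $G_v$ is perfect, and its proper normal subgroups are central. The group $\Gamma$ is a finitely generated cocompact lattice in $G$. It embeds Zariski densely in each $G_v$ and projects densely to every proper subproduct. By the Howe--Moore theorem, the matrix coefficients of $L^2_0(X)$ vanish at infinity on $G$. Infinite normal subgroups of $\Gamma$ have finite index, so $\Hom(\Gamma,\R)=0$. An infinite commensurated subgroup is Zariski dense, because $\Gamma$ normalizes the identity component of its Zariski closure.

Fix a maximal split torus of $G_v$ and a system of simple roots. Let $\fa_v$ be the real span of the cocharacters, on which the Weyl group acts irreducibly. An \textit{integral} element $a$ is the value of a cocharacter at the inverse of a uniformizer. We identify it with the vector of $\fa_v$ on which each root $\alpha$ takes the value $\log|\alpha(a)|$. A linear form on $\fa_v$ is \textit{dominant} if it is non-negative on the simple coroots.

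A non-zero integral $a$ in the closed positive chamber defines the parabolic subgroup
\[
Q=\{q\in G:\ (a^{-n}qa^n)_{n\geq0}\text{ is bounded}\}=Z_G(a)\,V^+ .
\]
It contains $G_w$ for all $w\neq v$. We write $V^-$ for the opposite unipotent radical. The sum of the roots in $V^+$, with multiplicities, is $2\rho_Q$, and the sum of all positive roots is $2\rho$. For a simple root $\alpha$, let $M_\alpha\leq G_v$ be the rank one group generated by the root groups of $\pm\alpha$.

\subsection{Spectral estimates}
Let $M$ be one of the groups $G_w$ or $M_\alpha$, and let $m\neq e$ be an integral element in its closed positive chamber. A unitary representation $\pi$ of $M$ \textit{decays at rate $\eta$ along $m$} if for every compact open $M_0\leq M$ there is $C$ such that
\[
|\langle\pi(m^{-n})f,f'\rangle|\leq Ce^{-\eta n/2}\|f\|\,\|f'\|
\qquad(n\geq0;\ f,f'\text{ fixed by }M_0).
\]
By \cite{CHH}, a representation with a dense set of vectors whose coefficients are almost square integrable is tempered, and a tempered representation decays at every rate $\eta<2\rho(m)$.

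\begin{lemma}\label{lem:spec}
\begin{enumerate}
\item If $v$ is good, then $L^2_0(X)$ is tempered for each $M_\alpha\leq G_v$.
\item Each $G_w$ has a spectral gap on $L^2_0(X)$, and its representation on $L_0^2(\bar X)$ decays at a positive rate.
\item If $\bG$ has type $A_1$, then $L^2_0(\bar X)$ is tempered for each $G_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $G_v$ is quasi-split. Its relative root system is reduced. Oh's theorem \cite[Theorem~1.1]{Oh} applies to any unitary representation without invariant vectors and any strongly orthogonal set $\mathcal S$ of positive roots. It bounds the coefficients of smooth vectors at an element $t$ of the positive chamber by $C_\varepsilon\prod_{\beta\in\mathcal S}|\beta(t)|^{-1/2+\varepsilon}$.

If $\alpha$ has multiplicity one, take $\mathcal S=\{\alpha\}$. Otherwise $\alpha$ is a short root of multiplicity two in a system of type $B$, $C$ or $F_4$. Then $2\alpha=\beta_1+\beta_2$ with strongly orthogonal long roots $\beta_i$, and we take $\mathcal S=\{\beta_1,\beta_2\}$. After conjugating $\alpha^\vee$ into the positive chamber, we find in both cases that the coefficients are almost square integrable on $M_\alpha$.

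If $G_v=\SL_m(D)$, then $M_\alpha=\SL_2(D)$ normalizes an abelian unipotent subgroup $D^2$. This subgroup has no invariant vectors, and $M_\alpha$ acts transitively on its non-trivial characters with amenable stabilizer. By Mackey's theorem the representation of $M_\alpha$ is induced from an amenable group, so it is tempered.

(2) For $\bar X$ this is Clozel's theorem \cite{Cl}; see \cite[\S3]{GMO} for the form stated here. Suppose that $G_w$ has almost invariant real unit vectors $f_n\in L^2_0(X)$. By ergodicity they tend weakly to zero. The averages $h_{nn'}$ of $f_nf_{n'}$ over the fibers of $X\to\bar X$ are almost invariant in $L^1(\bar X)$. Apply the spectral gap on $\bar X$ to the square roots of their positive and negative parts. It follows that $h_{nn'}$ is close in $L^1$ to the constant $\langle f_n,f_{n'}\rangle$ when $n,n'$ are large. Let $d$ be the degree of the cover, and take $d+1$ large, widely separated indices. On some fiber we obtain $d+1$ almost orthonormal vectors in $\R^d$, which is impossible.

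(3) Here $\bG$ is the norm one group of a totally definite quaternion algebra. By the Jacquet--Langlands correspondence, the constituents of $L^2_0(\bar X)$ come from Hilbert cusp forms of parallel weight two. These satisfy the Ramanujan conjecture at all finite places \cite{Bl}.
\end{proof}

\subsection{Completions and the growth of indices}
A \textit{completion} is a homomorphism from $\Gamma$, with dense image, to a second countable, totally disconnected, locally compact group $H$, together with a compact open subgroup $K\leq H$. We omit the homomorphism from the notation and write $\Lambda$ for the preimage of $K$. This is a commensurated subgroup, and every commensurated subgroup arises in this way \cite[\S3]{SW}. The group $H$ is compactly generated, and it is unimodular because $\Hom(\Gamma,\R)=0$. On compact open subgroups of equal Haar measure,
\[
d(K_1,K_2)=\log[K_1:K_1\cap K_2]
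\]
is a metric.

Choose a compact open $J\leq G$ such that $\Gamma$ acts freely on $G/J$. Choose $\omega:G\to\Gamma$ with $\omega(e)=e$ and $\omega(\gamma gj)=\gamma\omega(g)$ for $\gamma\in\Gamma$ and $j\in J$. Then $\omega(g)^{-1}g$ stays in a compact set. For an open subgroup $K'\leq K$ put $K'(g)=\omega(g)K'\omega(g)^{-1}$, and define
\[
F(x,q)=d\big(K(g),K(gq)\big)\qquad(x=\Gamma g\in X,\ q\in G).
\]
This function is locally constant, and $F(x,qq')\leq F(x,q)+F(xq,q')$. Set
\[
\ell(q)=\lim_n\frac1n\int_XF(x,q^n)\,dx .
\]
Then $\ell$ is invariant under inversion and conjugation, and subadditive on commuting elements. It therefore defines a Weyl invariant seminorm $\ell_v$ on each $\fa_v$. By irreducibility, $\ell_v$ is zero or a norm.

\subsection{Stable subgroups and their Radon--Nikodym cocycle}
Let $\Sub(H)$ be the Chabauty space of closed subgroups of $H$. For $U\in\Sub(H)$ with Haar measure $m_U$, and compact open subgroups $K_1,K_2$, put
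\[
\Delta_U(K_1,K_2)=\log m_U(K_2\cap U)-\log m_U(K_1\cap U).
\]
The number $[K_i\cap U:K_1\cap K_2\cap U]$ counts the cosets of $K_1\cap K_2$ in $K_i$ that meet $U$. This has two consequences. First, $|\Delta_U(K_1,K_2)|\leq d(K_1,K_2)$ when $K_1$ and $K_2$ have equal measure. Second, $\Delta_U(K_1,K_2)$ passes to the limit along decreasing intersections of closed subgroups, and along closures of increasing unions.

A group is \textit{locally elliptic} if each compact subset lies in a compact subgroup.

\begin{proposition}\label{prop:stable}
Let $a$ be a non-zero integral element of the closed positive chamber of $\fa_v$, with parabolic subgroup $Q$. There is a Borel map $U:G\to\Sub(H)$ with locally elliptic values such that $U(\gamma gq)=\gamma U(g)\gamma^{-1}$ for $\gamma\in\Gamma$, $q\in Q$, and
\begin{equation}\label{eq:mean}
\int_X\Delta_{U(g)}\big(K(g),K(ga)\big)\,dx=\ell(a).
\end{equation}
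\end{proposition}

\begin{proof}
Let $\tau_0,\tau_1,\dots$ be independent random variables, uniformly distributed in $(0,1)$. For an open subgroup $K'\leq K$ define
\[
U_{K'}(g)=\overline{\bigcup_{\varepsilon>0}\ \bigcap_{i\geq0,\ \tau_i<\varepsilon}K'(ga^i)} .
\]
Almost surely this is the closure of an increasing union of compact subgroups. It does not depend on any finite set of the $\tau_i$. By Kolmogorov's zero-one law, applied to the countably many events that it meets a given compact open coset, it is almost surely constant. We denote the constant value again by $U_{K'}(g)$. It is Borel in $g$ and $\Gamma$-equivariant, and $U_{K'}(ga)=U_{K'}(g)$. Put
\[
U(g)=\bigcap_{K'}U_{K'}(g).
\]

If $q\in Q$, the elements $a^{-i}qa^i$ are bounded, so $\omega(ga^i)^{-1}\omega(gqa^i)$ takes finitely many values. Given $K'$, we can therefore find $K''$ with $K''(gqa^i)\subseteq K'(ga^i)$ for all $i\geq0$. Hence $U(gq)\subseteq U(g)$, and equality follows by symmetry.

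To see that $U(g)$ is locally elliptic, let $O=U_K(g)\cap K$, and let $\Omega=O\Omega O$ be a compact symmetric subset of $U_K(g)$. Then $\Omega=\Sigma O$ for a finite set $\Sigma$ contained in one of the compact subgroups above. The sets $\Omega^n=\Sigma^nO$ stay in a fixed compact set.

It remains to prove \eqref{eq:mean}. The inequality $\leq$ follows by telescoping from $|\Delta_U|\leq d$. For the converse, fix $K'$ and $\varepsilon$, and write
\[
K_i=K'(ga^i),\qquad W_{j,n}=\bigcap_{j\leq i\leq n,\ \tau_i<\varepsilon}K_i ,
\]
the empty intersection being $H$. Since $K_j\cap W_{j,n}=K_j\cap W_{j+1,n}$, we have
\[
\sum_{j=0}^{n-1}\Delta_{W_{j+1,n}}(K_j,K_{j+1})=\log\frac{m_H(K_n)}{m_H(K_0\cap W_{0,n})}\geq d(K_0,K_t).
\]
Here $t$ is the last index $i\leq n$ with $\tau_i<\varepsilon$, or $t=0$ if there is none. Take the expectation $\mathbb E$ over $x$ and $\tau$. We have $\mathbb E(n-t)\leq1/\varepsilon$, and $d(K_0,K_n)$ differs from $F(x,a^n)$ by a bounded amount. So the right side has expectation $n\ell(a)+o(n)$. By stationarity, the $j$-th term on the left has expectation $\mathbb E\,\Delta_{W_{1,n-j}}(K_0,K_1)$. Dividing by $n$ and using bounded convergence gives
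\[
\mathbb E\,\Delta_{W_{1,\infty}}(K_0,K_1)\geq\ell(a).
\]
Letting $\varepsilon\to0$, we obtain $\int_X\Delta_{U_{K'}(g)}(K'(g),K'(ga))\,dx\geq\ell(a)$.

Replacing the pair $(K'(g),K'(ga))$ by $(K(g),K(ga))$ changes the integrand by the coboundary of the bounded function $\Delta_{U_{K'}(g)}(K'(g),K(g))$ on $X$. The integral is unchanged. Finally let $K'$ decrease to the trivial group.
\end{proof}

Define $\phi(g)=\Delta_{U(g)}(K,K(g))$. This function is bounded on compact sets, and
\begin{equation}\label{eq:phi}
\begin{aligned}
\phi(\gamma g)-\phi(g)&=\Delta_{U(g)}(\gamma^{-1}K\gamma,K)&&(\gamma\in\Gamma),\\
\phi(gq)-\phi(g)&=\Delta_{U(g)}\big(K(g),K(gq)\big)&&(q\in Q).
\end{aligned}
\end{equation}
The first line is the Radon--Nikodym cocycle, over $G/Q$, of the Haar measures of the groups $U(g)$ normalized on $K$. It vanishes on $\Lambda$. The second line is its induced form. It descends to a cocycle $b(q)\in L^\infty(X)$ of $Q$, with $|b(q)|\leq F(\cdot,q)$.

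The next step is where the commuting group acts. In this Hilbert space form the argument is close to those of \cite{KS,Sh}.

\begin{proposition}\label{prop:RN}
Suppose that $a$ commutes with a subgroup $M\leq G$ that has a spectral gap on $L^2_0(X)$. Then there are a continuous homomorphism $\chi:Q\to\R$ and a function $u\in L^2(X)$ such that, for every $q\in Q$,
\begin{equation}\label{eq:RN}
b(q)(x)=\chi(q)+u(xq)-u(x)\qquad\text{for a.e. }x.
\end{equation}
Moreover $|\chi|\leq\ell$ on $Q$, $\chi(a)=\ell(a)$, and $u$ is invariant under $Q_0=Q\cap J$.
\end{proposition}

\begin{proof}
Put $\chi(q)=\int b(q)$ and $b_0=b-\chi$. Then $\chi$ is a homomorphism, $|\chi|\leq\ell$, and $\chi(a)=\ell(a)$ by \eqref{eq:mean}. Both $b$ and $\chi$ vanish on $Q_0$. For $m\in M$ we have
\[
(m-1)\,b_0(a^n)=(a^n-1)\,b_0(m).
\]
By the spectral gap, $b_0(a^n)$ is bounded in $L^2_0(X)$. Hence $b_0(a)=(a-1)u$ for some $u$.

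The continuous cocycle $b_1(q)=b_0(q)-(q-1)u$ vanishes at $a$, so $b_1(a^{-n}qa^n)=a^{-n}b_1(q)$. If $q$ commutes with $a$, then $b_1(q)$ is $a$-invariant and hence zero. If $q\in V^+$, then $a^{-n}qa^n\to e$, and again $b_1(q)=0$. This proves \eqref{eq:RN}, which in turn gives the invariance of $u$.
\end{proof}

Propositions~\ref{prop:stable} and~\ref{prop:RN} together prove Theorem~\ref{thm:key}. The homomorphism $\chi$ is trivial on the factors $G_w$ with $w\neq v$, and we regard it as a linear form on $\fa_v$.

\section{Vanishing of the index growth}\label{sec:vanish}

Throughout this section we fix a completion. The goal is the following.

\begin{thm}\label{thm:vanish}
\begin{enumerate}
\item If $\Lambda$ is unbounded in $G_v$ and $\ell_w=0$ for some $w\neq v$, then $\ell_v=0$.
\item If $\bG$ has type $A_1$ and $\Lambda$ is unbounded in every $G_v$, then $\ell_v=0$ for all $v$.
\item If $v$ is good and $\Lambda$ is unbounded in $G_v$, then $\ell_v=0$.
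\end{enumerate}
\end{thm}

We first outline the strategy, which is to estimate the tail of $u$ in two ways. An element of $\Lambda$ is a long path in $G$ along which $K$ does not move, and it forces $u$ to be large on a small set. On the other hand, $u$ varies at a controlled speed along the commuting group $M$, and $M$ spreads small sets at the rate of its spectral gap. For a tempered representation and a well chosen direction, these two effects balance exactly. A spectral gap for $\Lambda$ on the flag variety then tips the balance. The use of temperedness to obtain optimal rates of spreading is familiar from the work of Ghosh, Gorodnik and Nevo \cite{GGN}.

\subsection{Spreading by the commuting group}
Let $a,M,\chi,u$ be as in Proposition~\ref{prop:RN}, with $M=G_w$ or $M=M_\alpha$. Let $m\in M$ be as in Section~\ref{sec:prelim}, and let $g=a^Tm$ for an integer $T\geq0$. Assume that some compact open subgroup $V_0\leq V^-$ satisfies
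\begin{equation}\label{eq:contract}
g^nV_0g^{-n}\subseteq J\qquad(n\geq0).
\end{equation}
This holds for $M=G_w$ and $T=0$, and for $M=M_\alpha$ and large $T$.

\begin{proposition}\label{prop:tail}
Suppose that $L^2_0(\bar X)$ decays at rate $\eta$ along $m$. Then $e^{su}\in L^1(X)$ for every $s\geq0$ with $s\big(\ell(g)-\chi(g)\big)<\eta$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and let $B_n=\{x:F(x,g^{-n})>n(\ell(g)+\varepsilon)\}$. By Kingman's theorem, $|B_n|\to0$. By \eqref{eq:contract}, $B_n$ is $V_0$-invariant. The set $Q_0V_0$ is open in $J$, and its Haar measure is the product measure. Hence, for \textit{every} $x\in X$, the proportion of $p\in Q_0$ with $xp\in B_n$ is at most $C|B_n|$. So for all large $n$,
\begin{equation}\label{eq:uniform}
|E\cap B_n|\leq\tfrac14|E|\qquad\text{for every $Q_0$-invariant set }E.
\end{equation}

Let $Y$ be the union of the fibers of $X\to\bar X$ on which $u\leq t_0$, with $t_0$ so large that $|Y|\geq1/2$. Put
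\[
E_n=\big\{x:\ u(x)>t_0+n(\ell(g)-\chi(g)+\varepsilon)\big\}.
\]
Both sets are $Q_0$-invariant. By \eqref{eq:RN}, almost everywhere,
\[
u(x)\leq u(xg^{-n})-n\chi(g)+F(x,g^{-n}).
\]
Thus a point $x\in E_n$ with $xg^{-n}\in Y$ lies in $B_n$. The function $a^{-Tn}1_Y$ belongs to $L^2(\bar X)$ and is fixed by $M\cap J$. The same holds for the projection of $1_{E_n}$ to $L^2(\bar X)$. Using \eqref{eq:uniform} and the decay, we get
\[
\tfrac14|E_n|\geq\langle g^{-n}1_Y,1_{E_n}\rangle\geq\tfrac12|E_n|-Ce^{-\eta n/2}|E_n|^{1/2}.
\]
Therefore $|E_n|\leq16C^2e^{-\eta n}$ for large $n$. Since $\varepsilon$ is arbitrary, the claim follows.
\end{proof}

\subsection{The contribution of the commensurated subgroup}
Let $J_v\leq G_v$ be a special maximal compact subgroup and $P_v$ the minimal standard parabolic subgroup. Let $\sigma:G_v\times G_v/P_v\to\fa_v$ be the Iwasawa cocycle. Each flag variety $G/Q$ carries the $J_v$-invariant probability measure $\nu$. For a character $\chi$ of $Q$, the function $\chi\sigma(h,\cdot)$ descends to $G/Q$. The Jacobian of $h\in G_v$ at $y\in G/Q$ is $e^{-2\rho_Q\sigma(h,y)}$.

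\begin{lemma}\label{lem:boundary}
Suppose that $\Lambda$ is unbounded in $G_v$. There are $\theta\in\fa_v$ and $\delta>0$ with the following property. Let $Q$ be any parabolic subgroup as above, $\chi$ a character of $Q$, and $s\geq0$. Let $\psi\in L^1(G/Q,\nu)$ satisfy $e^{-s\psi}\in L^1(G/Q,\nu)$ and
\begin{equation}\label{eq:psi}
\psi(\lambda y)=\psi(y)-\chi\sigma(\lambda,y)\qquad(\lambda\in\Lambda,\text{ a.e. }y).
\end{equation}
Then $s\chi(\theta)\leq2\rho_Q(\theta)-\delta$. Moreover, every non-zero dominant form is positive at $\theta$.
\end{lemma}

\begin{proof}
The group $\Lambda$ is Zariski dense and unbounded. By Furstenberg's lemma \cite[\S3.2]{Zi}, applied in an irreducible projective embedding, it preserves no probability measure on $G/Q$. By compactness, some finite symmetric subset of $\Lambda$ containing $e$ preserves no probability measure on any of the finitely many spaces $G/Q$. Let $\mu$ be the uniform measure on this subset. Almost invariant vectors in the quasi-regular representation $\pi_Q$ on $L^2(G/Q)$ would produce an invariant measure. So there is $\delta>0$ with $\|\pi_Q(\mu)\|\leq e^{-\delta/2}$ for all $Q$. Let $\theta$ be a limit point of the bounded sequence
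\[
\theta_n=\frac1n\iint\sigma(\lambda,y)\,d\nu(y)\,d\mu^{*n}(\lambda).
\]

Put $f=e^{-s\psi/2}\in L^2(G/Q)$. By a change of variables, \eqref{eq:psi} and Jensen's inequality,
\begin{align*}
e^{-\delta n/2}\|f\|\geq\langle\pi_Q(\mu)^n1,f\rangle
&=\iint e^{-\rho_Q\sigma(\lambda,y)}f(\lambda y)\,d\nu\,d\mu^{*n}\\
&\geq\exp\Big(\frac n2\big(s\chi-2\rho_Q\big)(\theta_n)-\frac s2\int\psi\,d\nu\Big).
\end{align*}
Letting $n\to\infty$ gives the inequality. Taking $\chi=0$ and $\psi=0$ gives $\rho_Q(\theta)>0$ for every $Q$. The forms $\rho_Q$ with $Q$ maximal span the cone of dominant forms.
\end{proof}

\begin{cor}\label{cor:basic}
In the setting of Proposition~\ref{prop:tail}, if $\Lambda$ is unbounded in $G_v$, then
\begin{equation}\label{eq:basic}
\eta\,\chi(\theta)\leq\big(\ell(g)-\chi(g)\big)\big(2\rho_Q(\theta)-\delta\big).
\end{equation}
\end{cor}

\begin{proof}
Lift $u$ to $G$ and put $\Psi=\phi-u$. By \eqref{eq:phi} and \eqref{eq:RN}, $\Psi$ is left $\Lambda$-invariant and $\Psi(hq)=\Psi(h)+\chi(q)$ for $q\in Q$. After a change on a null set, the second identity holds everywhere. Then $\psi(jQ)=\Psi(j)$, for $j\in J_v$, defines a function on $G/Q$ that satisfies \eqref{eq:psi}. Since $\phi$ is bounded on compact sets, $\psi$ is integrable, and $e^{-s\psi}$ is integrable whenever $e^{su}$ is. Combine Lemma~\ref{lem:boundary} with Proposition~\ref{prop:tail}, and let $s$ increase.
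\end{proof}

\subsection{Choosing the direction}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
In each case Lemma~\ref{lem:spec} supplies the spectral gap needed for Proposition~\ref{prop:RN}.

(1) Take $a\in\fa_v$ regular, $M=G_w$ and $g=m$. Then $\ell(g)=\chi(g)=0$ and $\eta>0$, so \eqref{eq:basic} gives $\chi(\theta)\leq0$. For a simple reflection $r$ we have $\chi(ra)\leq\ell(ra)=\ell(a)=\chi(a)$. Hence $\chi$ is dominant, and therefore zero. Thus $\ell(a)=0$ and $\ell_v=0$.

(2) Here $|S|\geq2$, and $\ell_v=2c_v\rho$ on the positive chamber for some $c_v\geq0$. Choose $v$ with $c_v$ maximal, and any $w\neq v$. Take $a\in\fa_v$, $M=G_w$ and $g=m$. Then $\chi=2c_v\rho$ and $\ell(g)-\chi(g)=2c_w\rho(m)$. By Lemma~\ref{lem:spec}(3) we may let $\eta$ tend to $2\rho(m)$. Now \eqref{eq:basic} reads
\[
c_v\cdot2\rho(\theta)\leq c_w\big(2\rho(\theta)-\delta\big)\leq c_v\big(2\rho(\theta)-\delta\big),
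\]
so $c_v=0$.

(3) Suppose that $\ell=\ell_v$ is a norm. For a simple root $\alpha$, let $\mathcal F_\alpha$ be the face of the positive chamber on which $\alpha$ vanishes and the other simple roots are positive. For $a\in\mathcal F_\alpha$ put
\[
c(a)=\frac1{2\rho(\alpha^\vee)}\inf_{T>0}\big(\ell(Ta+\alpha^\vee)-T\ell(a)\big).
\]
The infimum is the limit as $T\to\infty$, and it equals the one-sided derivative of $\ell$ at $a$ in the direction $\alpha^\vee$. It is non-negative, by convexity and Weyl invariance. Let $c$ be the infimum of $c(a)$ over all $\alpha$ and all integral $a\in\mathcal F_\alpha$. The function $c(\cdot)$ is scale invariant and upper semicontinuous, so $c(a)\geq c$ at every point of every face.

\textit{Step 1.} For $x$ in the closed chamber, $\beta$ simple and $t\geq0$,
\begin{equation}\label{eq:monotone}
\ell(x+t\beta^\vee)-\ell(x)\geq c\cdot2\rho(t\beta^\vee).
\end{equation}
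By continuity we may assume that $x$ is regular. The ray from $x$ in the direction $-\beta^\vee$ meets $\mathcal F_\beta$, since the other simple roots do not decrease along it. Convexity of $\ell$ on this line gives \eqref{eq:monotone}.

\textit{Step 2.} Let $a\in\mathcal F_\alpha$ be integral. It commutes with $M_\alpha$, so Proposition~\ref{prop:RN} gives a character $\chi_a$ of $Q=Q_\alpha$. We claim that $\chi_a-2c\rho_Q$ is dominant.

Both $\chi_a$ and $\rho_Q$ vanish on $\alpha^\vee$. For a simple root $\beta\neq\alpha$, put $z=\beta^\vee+t\alpha^\vee$ with $t=-\alpha(\beta^\vee)/2\geq0$, so that $\alpha(z)=0$. For small $\varepsilon>0$, the points $a-\varepsilon z$ and $a-\varepsilon\beta^\vee$ lie in the closed chamber. Using $\chi_a\leq\ell$ and $\chi_a(a)=\ell(a)$, and then \eqref{eq:monotone} twice, we get
\[
\varepsilon\chi_a(z)\geq\ell(a)-\ell(a-\varepsilon z)\geq c\cdot2\rho(\varepsilon z).
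\]
Since $\chi_a(z)=\chi_a(\beta^\vee)$ and $\rho(z)=\rho_Q(z)=\rho_Q(\beta^\vee)$, the claim follows.

\textit{Step 3.} Take $M=M_\alpha$, let $m\in M$ be an integral positive multiple of $\alpha^\vee$, and let $g=a^Tm$. As $T\to\infty$, the number $\ell(g)-\chi_a(g)$ tends to $c(a)\cdot2\rho(m)$. By Lemma~\ref{lem:spec}(1) we may let $\eta$ tend to $2\rho(m)$. Step 2 and \eqref{eq:basic} give
\[
c\cdot2\rho_Q(\theta)\leq\chi_a(\theta)\leq c(a)\big(2\rho_Q(\theta)-\delta\big).
\]
Choose $\alpha$ and a sequence of integral $a\in\mathcal F_\alpha$ with $c(a)\to c$. We conclude that $c=0$ and $\chi_a(\theta)\to0$. The forms $\chi_a$ are dominant, so Lemma~\ref{lem:boundary} gives $\chi_a\to0$. This is impossible, since $\chi_a(a)=\ell(a)$ and $\ell$ is a norm.
\end{proof}

\section{From subexponential growth to compactness}\label{sec:compact}

\begin{thm}\label{thm:compact}
Consider a completion such that, for every $v\in S$, we have $\ell_v=0$ and $\Lambda$ is unbounded in $G_v$. Then $H$ is compact.
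\end{thm}

The passage from subexponential growth to an invariant structure through property~(T) follows the pattern of \cite{FM,BFH}. When $G$ has no Kazhdan factor, we obtain property~(T) for $H$ from Shalom's work on reduced cohomology, as in the normal subgroup theorems of \cite{BS,CS}.

Let $|\cdot|$ be the word length on $G$ for a compact generating set. By the Cartan decomposition, the hypothesis gives
\begin{equation}\label{eq:sublinear}
\int_XF(x,q)\,dx=o(|q|).
\end{equation}
Fix a compact symmetric generating set $\Omega=K\Omega K$ of $H$. In a double coset of $K$, each left coset meets each right coset in an open set. By unimodularity there are equally many cosets of each kind. So there is a finite set $\Sigma\subset\Gamma$ that represents the left cosets and also the right cosets in $\Omega$. Then $\Omega^n=\Sigma^nK$. (This lifting of paths to a dense subgroup is also used in \cite{BHO}.)

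\begin{lemma}\label{lem:uniform}
If $|S|\geq2$, then $\max_{h\in\Omega^n}d(K,hKh^{-1})=o(n)$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma$ we have $d(K,\gamma K\gamma^{-1})=F(\Gamma e,\gamma)$. It therefore suffices to show that $\sup_xF(x,q)=o(|q|)$ for $q$ in a single factor $G_v$. Fix $w\neq v$ and $\varepsilon>0$. By \eqref{eq:sublinear}, there is $L\geq1$ with $\int F(x,q)\,dx\leq\varepsilon L$ for all $q\in G_v$ with $|q|\leq L$.

These functions $F(\cdot,q)$ form a finite set. They are invariant under a common compact open subgroup $J'=\prod_{v'\in S}J'_{v'}$, and $X/J'$ is finite. By Howe--Moore there is $m\in G_w$ such that
\[
\int_{J'}F(xjm,q)\,dj\leq2\varepsilon L\qquad(x\in X,\ q\in G_v,\ |q|\leq L).
\]
The components of $j$ outside $w$ commute with $m$, so the integral may be taken over $J'_w$ alone. Let $q=q_1\cdots q_n$ with $q_i\in G_v$ and $|q_i|\leq L$. For $j\in J'_w$ the element $jm$ commutes with every $q_i$, so
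\[
F(x,q)\leq C_m+\sum_{i=1}^nF(xq_1\cdots q_{i-1}jm,\,q_i),
\]
where $C_m$ does not depend on $x$ or $q$. Averaging over $j$ gives $F(x,q)\leq C_m+2\varepsilon Ln$.
\end{proof}

\begin{lemma}\label{lem:T}
If $|S|\geq2$, then $H$ has property~(T).
\end{lemma}

\begin{proof}
Suppose not. By \cite[Theorem~6.1]{Sh}, there is a unitary representation $\pi$ of $H$ with non-zero reduced first cohomology. Since $\Hom(H,\R)=0$, we may assume that $\pi$ has no invariant vectors.

Let $\Sigma'$ be the multiset $\Sigma\sqcup\Sigma^{-1}$, which represents each coset in $\Omega/K$ twice. The cocycles that vanish on $K$ form a Hilbert space for the norm $(\sum_{h\in\Sigma'}\|\kappa(h)\|^2)^{1/2}$. Choose $\kappa\neq0$ orthogonal to the coboundaries of $K$-fixed vectors. The vector $\zeta=\sum_{h\in\Sigma'}\kappa(h)$ is $K$-fixed, and for every vector $\xi$,
\[
\sum_{h\in\Sigma'}\langle\kappa(h),\pi(h)\xi-\xi\rangle=-2\langle\zeta,\xi\rangle .
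\]
Taking $\xi=\zeta$ gives $\zeta=0$. Hence $\kappa$ is orthogonal on $\Sigma'$ to all coboundaries, and $\kappa|_\Gamma$ is non-zero in the reduced cohomology of $\Gamma$.

Shalom's superrigidity theorem \cite[Theorem~4.1]{Sh} now gives a non-zero closed $\Gamma$-invariant subspace on which $\pi|_\Gamma$ extends to a continuous representation of some $G_v$. By density this subspace is $H$-invariant, so it contains a non-zero vector fixed by an open subgroup of $K$. That vector is fixed by a subgroup of finite index in $\Lambda$, which is unbounded in $G_v$. By Howe--Moore it is fixed by $G_v$, hence by $\Gamma$ and by $H$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Let $\pi$ be the conjugation representation of $H$ on $L^2(H)$, with $m_H(K)=1$. Then
\[
\langle\pi(h)1_K,1_K\rangle=e^{-d(K,hKh^{-1})}.
\]
We claim that $\pi$ has a non-zero invariant vector.

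If $|S|\geq2$, let $\mu$ be the normalized Haar measure on $\Omega$, enlarging $\Omega$ if necessary so that it contains $K$. Lemma~\ref{lem:uniform} gives $\langle\pi(\mu)^n1_K,1_K\rangle\geq e^{-o(n)}$. So $\|\pi(\mu)\|=1$, and Lemma~\ref{lem:T} proves the claim.

If $|S|=1$, then $G$ has property~(T). In $\mathrm{Ind}_\Gamma^G\pi$, the vector $g\mapsto1_{K(g)}$ has matrix coefficient $\int e^{-F(x,q)}dx$. By Jensen's inequality and \eqref{eq:sublinear}, this is at least $e^{-o(|q|)}$. As before, the induced representation has an invariant vector, and hence so does $\pi$.

Let $f\neq0$ be invariant. Then $f*f^*$ is continuous, invariant under conjugation, non-zero at $e$, and vanishes at infinity. So $H$ has a compact, conjugation invariant neighborhood of $e$. Let $K'$ be a compact open subgroup inside it. All conjugates of $K'$ lie in this compact set, so the indices $[K':K'\cap hK'h^{-1}]$ are bounded. By the theorem of Schlichting and Bergman--Lenstra \cite{BL}, $\Lambda$ is commensurable with a normal subgroup of $\Gamma$. Since $\Lambda$ is infinite, it has finite index. Thus $K$ has finite index in $H$.
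\end{proof}

\section{Splitting off a bounded place}\label{sec:spare}

We now prove Theorem~\ref{thm:spare}. The completion maps onto $G_v$, and the stable subgroups will show that, modulo a locally elliptic radical, the kernel has a centralizer that also maps onto $G_v$. Recall that a locally compact group has a largest closed, normal, locally elliptic subgroup. This radical is topologically characteristic, and the quotient has trivial radical \cite[\S4.D]{CH}.

\begin{proof}[Proof of Theorem~\ref{thm:spare}]
Let $S'$ be the set of places at which $\Lambda$ is unbounded. It is non-empty because $\Gamma$ is discrete. Passing to a subgroup of finite index in $\Lambda$, we may assume that $S=S'\cup\{v\}$ and that $\Gamma\leq\bG(\cO_S)$.

\textit{Step 1: the kernel.} The closure $J'$ of $\Lambda$ in $G_v$ is an infinite compact $p$-adic Lie group. Its Lie algebra over $\Q_p$ is normalized by the dense group $\Gamma$, so it is a non-zero ideal. Hence $J'$ is open.

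Let $H$ be the closure of $\Gamma$ in the product of $G_v$ with a completion along $\Lambda$. The closure $K$ of $\Lambda$ in $H$ is compact and open, and its preimage is $\Lambda$. The projection $\mathrm{pr}:H\to G_v$ maps $K$ onto $J'$, so it is open and surjective. Let $N$ be its kernel. The $S'$-arithmetic group $\Gamma'=\Gamma\cap\mathrm{pr}^{-1}(J')$ is finitely generated and dense in $NK$. So $NK$ and $N$ are compactly generated. If $N$ is compact, then $\Lambda$ has finite index in $\Gamma'$, as required.

A compactly generated locally elliptic group is compact. We may therefore divide $H$ by the locally elliptic radical of $N$, and assume that this radical is trivial. It remains to prove that $N$ is trivial.

\textit{Step 2: the centralizer $C$ of $N$ maps onto $G_v$.} Let $a\in\fa_v$ be regular and integral. Indices can only decrease under $\mathrm{pr}$, so $\ell(a)\geq2\rho(a)>0$. Proposition~\ref{prop:stable} gives a $\Gamma$-equivariant map $y\mapsto U_y$ on $G_v/P_v$. By \eqref{eq:mean} and the ergodicity of $a$, the group $U_y$ is infinite for almost every $y$.

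The group $H$ acts on $G_v/P_v$ through $\mathrm{pr}$, and on $\Sub(H)$ by conjugation. The resulting action on measurable maps is continuous for convergence in measure. Since $\Gamma$ is dense, the map $y\mapsto U_y$ is $H$-equivariant. But $N$ acts trivially on $G_v/P_v$. Using a countable dense subset of $N$, we see that $N$ normalizes $U_y$ for almost every $y$.

Then $U_y\cap N$ is a locally elliptic normal subgroup of $N$, so it is trivial. Hence $U_y$ commutes with $N$ and embeds in $G_v$. Thus $\mathrm{pr}(C)$ is an infinite normal subgroup of $G_v$, and $\mathrm{pr}(C)=G_v$. In particular $H=NC$.

\textit{Step 3: $\bar H=H/C$ is compact.} Consider the completion $\bar H$, with $\bar K$ the image of $K$. By Step 2, the preimage in $\Gamma$ of any open subgroup of $\bar H$ is dense in $G_v$. The preimage of $\bar K$ also contains $\Lambda$, so it is unbounded at every place of $S$.

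Form $U$ and $\phi$ for $\bar H$ and $a$. For $\gamma\in\Gamma$, the function $\phi(\gamma g)-\phi(g)$ descends to $G_v/P_v$. By \eqref{eq:phi}, it is invariant under the preimage of $\bar K\cap\gamma^{-1}\bar K\gamma$. That group is dense in $G_v$, so the function is almost everywhere constant. These constants form a homomorphism $\Gamma\to\R$ and therefore vanish. So $\phi$ is a bounded function on $X$, and \eqref{eq:mean} gives $\ell_v=0$ for $\bar H$. Theorem~\ref{thm:vanish}(1) gives $\ell_w=0$ for all $w\in S'$. By Theorem~\ref{thm:compact}, $\bar H$ is compact.

\textit{Step 4.} We have $N/Z(N)\cong\bar H$, so the commutator subgroup of $N$ has compact closure \cite{GM}. The radical of $N$ is trivial, so $N$ is abelian and has no non-trivial compact subgroup. Hence $N\cong\Z^r$, and $N$ is central in $H=NC$. The continuous cohomology $H^2(G_v,\R)$ vanishes \cite[Chapter~X]{BoW}. So the inclusion $N\to\R^r$ extends to a continuous homomorphism on $H$. This homomorphism vanishes on the dense subgroup $\Gamma$, and therefore $r=0$.
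\end{proof}

\section{The conjecture for definite groups}\label{sec:end}

From now on $S$ may be infinite. The next lemma is essentially due to Venkataramana; see \cite{LZ}.

\begin{lemma}\label{lem:over}
Let $\Gamma$ be $S$-arithmetic, and let $\Lambda\leq\Gamma$ contain an infinite $S_1$-arithmetic group $\Gamma_1$, with $S_1\subseteq S$ finite. Then $\Lambda$ is $S'$-arithmetic for some $S'\subseteq S$.
\end{lemma}

\begin{proof}
Take closures in the restricted product of the groups $G_w$, $w\in S\setminus S_1$. By strong approximation, the closure $O$ of $\Gamma_1$ is compact and open. So the closure $L$ of $\Lambda$ is open, and $\Gamma\cap L=\Lambda\,(\Gamma\cap O)$. Since $\Gamma_1$ has finite index in $\Gamma\cap O$, the group $\Lambda$ has finite index in $\Gamma\cap L$.

Let $S_2$ be the set of places $w$ at which $L$ is unbounded. For $w\in S_2$, the projection of $L$ is all of $G_w$ by the Tits--Prasad theorem \cite{Pr}. The open subgroup $L\cap G_w$ is then normal in $G_w$, so $G_w\subseteq L$. For all but finitely many $w\notin S_2$, the projection of $L$ is the maximal compact subgroup $\bG(\cO_w)$. Hence $\Gamma\cap L$ is $(S_1\cup S_2)$-arithmetic.
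\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda$ be an infinite commensurated subgroup. After intersecting with $\bG(\cO_S)$, we may assume that $\Gamma\leq\bG(\cO_S)$.

Suppose that $S$ is infinite. Torsion subgroups of $\mathrm{GL}_n(k)$ are finite, so $\Lambda_1=\Lambda\cap\bG(\cO_{S_0})$ is infinite for some finite $S_0\subset S$. Choose an isotropic place $v\in S\setminus S_0$. Then $\Lambda_1$ is commensurated by $\Gamma\cap\bG(\cO_{S_0\cup\{v\}})$ and is bounded at $v$. Theorem~\ref{thm:spare} and Lemma~\ref{lem:over} prove (c).

Now let $S$ be finite. By Theorem~\ref{thm:spare}, we may assume that $\Lambda$ is unbounded in every $G_v$. Take a completion along $\Lambda$. In case (a), all the $\ell_v$ vanish by Theorem~\ref{thm:vanish}(2). In case (b), $\ell_v$ vanishes at the good place by Theorem~\ref{thm:vanish}(3), and then at the other places by Theorem~\ref{thm:vanish}(1). By Theorem~\ref{thm:compact}, $\Lambda$ has finite index in $\Gamma$.
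\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By the arithmeticity theorem \cite[Chapter~IX]{Ma}, $\Gamma$ is commensurable with an $S$-arithmetic subgroup of a definite group, where $S$ has a single isotropic place. That place is good. Theorem~\ref{thm:main}(b) gives the first assertion.

For the second, consider the preimage of a compact open subgroup of the target. It is commensurated. If it is finite, the image of $\Gamma$ is discrete. If it has finite index, the image is relatively compact.
\end{proof}

\begin{remark}\label{rem:left}
Hypotheses (a) and (b) were used only to obtain the optimal rate $2\rho(m)$ in Proposition~\ref{prop:tail}. Since the gain $\delta$ may be arbitrarily small, a weaker rate is not enough for our argument. Lattices in $p$-adic $\mathrm{SU}_5$, or in a product of two $p$-adic groups $\mathrm{SU}_3$, are examples that we do not cover. For these, Theorem~\ref{thm:spare} shows that a counterexample to Conjecture~\ref{conj} would have to be unbounded in every factor.
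\end{remark}

\end{document}
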